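\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\eps}{\epsilon}
\newcommand{\hh}{\mathsf h}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ss}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Noisy Reaction-Diffusion Fronts in the Plane\\ and the KPZ Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u$ solve
\[
\partial_tu=\Delta u+f(u)+\eps\sigma(u)\dot W
\]
in the plane, where $\dot W$ is white in time and has a fixed finite correlation length in space. Suppose that the deterministic equation has an invading front, of speed $c$, which is of bistable, ignition or pushed monostable type.

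We prove that on lengths $\eps^{-2}$ and times $\eps^{-4}$ the position of the front converges to the Hopf-Cole solution of the Kardar-Parisi-Zhang equation
\[
\partial_t\hh=\partial_y^2\hh+\tfrac c2(\partial_y\hh)^2+\nu\xi ,
\]
with an explicit $\nu$. It follows that a flat front has GOE Tracy-Widom fluctuations in the limit of weak noise followed by long time.
\end{abstract}

\section{Randomly perturbed fronts in the plane and the KPZ conjecture}

Our subject is the equation
\begin{equation}\label{spde}
\partial_tu=\partial_x^2u+\partial_y^2u+f(u)+\eps\sigma(u)\dot W,
\qquad t\ge0,\quad (x,y)\in\R^2,\quad 0\le u\le1,
\end{equation}
for small $\eps>0$. The functions $f$ and $\sigma$ are smooth on $[0,1]$, and
\begin{equation}\label{fcond}
f(0)=f(1)=\sigma(0)=\sigma(1)=0,\qquad f'(1)<0,\qquad\sigma\not\equiv0 .
\end{equation}
The noise is the spatial convolution $\dot W=\varrho*\dot\W$ of a space-time white noise $\dot\W$ with a kernel that does not depend on $\eps$:
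\begin{equation}\label{rhocond}
\varrho\in C_c^\infty(\R^2),\qquad\varrho(x,-y)=\varrho(x,y),\qquad\iint\varrho=1 .
\end{equation}
We assume that for $\eps=0$ there is a traveling front $U(x-ct)$,
\begin{equation}\label{front}
U''+cU'+f(U)=0,\qquad U'<0,\qquad U(-\infty)=1,\quad U(0)=\tfrac12,\quad U(\infty)=0,
\end{equation}
and that it is not pulled, in the sense that
\begin{equation}\label{pushed}
c>0,\qquad c^2>4f'(0),\qquad U(x)=O(e^{-\mu x})\ \text{ as }x\to\infty\text{ for some }\mu>c/2 .
\end{equation}
There are three classical families of examples \cite{AW}:
\begin{itemize}
\item bistable $f$ with $\int_0^1f>0$, such as $u(1-u)(u-a)$ with $0<a<\frac12$;
\item ignition $f$, which vanish on $[0,a]$ and are positive on $(a,1)$;
\item monostable $f$ whose minimal speed exceeds $2\sqrt{f'(0)}$, such as $u(1-u)(1+au)$ with $a>2$.
\end{itemize}
The second family models flame fronts. It also contains the KPP nonlinearity with a smooth Brunet-Derrida cutoff \cite{BD}. A typical noise coefficient is $\sigma(u)=u(1-u)$, which describes a fluctuating reaction rate.

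Equation (\ref{spde}) is understood in the mild It\^o sense. After $f$ and $\sigma$ are extended to functions in $C_c^\infty(\R)$, it has a unique solution by the usual Lipschitz theory \cite{Da}. The constants $0$ and $1$ are solutions, so by comparison $u$ stays in $[0,1]$.

In one dimension the effect of weak noise depends on the type of front. For pulled fronts with Fisher-Wright noise, Mueller, Mytnik and Quastel \cite{MMQ} proved the Brunet-Derrida prediction that the speed drops by $\pi^2|\log\eps^2|^{-2}$. Fronts with a spectral gap respond much less, and their position performs a slow Brownian motion. See \cite{Fu1}, \cite{BDP} for the bistable case and \cite{EFHP} for fully pushed fronts with Fisher-Wright noise.

In the plane the front is a curve $x=ct+h(t,y)$, and the main question is how this curve roughens. A straight front of slope $p$ advances along the $x$ axis at speed $c\sqrt{1+p^2}\simeq c+\frac c2p^2$. Curvature adds $\partial_y^2h$, and the noise kicks distant parts of the front independently. This is the reasoning by which Kardar, Parisi and Zhang \cite{KPZ} arrived at
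\begin{equation}\label{kpz}
\partial_t\hh=\partial_y^2\hh+\tfrac c2(\partial_y\hh)^2+\nu\xi ,
\end{equation}
with $\xi$ a space-time white noise. That fronts which are not pulled obey (\ref{kpz}) is a standard prediction of the physical theory. The pulled case, with and without a cutoff, has been the subject of a separate debate; see \cite{TvS}, \cite{Mo} and the review \cite{vS}.

Beginning with Bertini and Giacomin \cite{BG}, equation (\ref{kpz}) has been derived from many models. These include exclusion processes \cite{GJ}, \cite{DT}, directed polymers \cite{AKQ}, and general growth rules in continuous \cite{HQ} and discrete \cite{AC} space. In all of these the height, its gradient or its exponential is the basic variable of a $1+1$ dimensional model. In (\ref{spde}) there is no such variable. The interface has to be extracted from a field in the bulk, and it interacts with infinitely many other modes.

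For (\ref{spde}) itself, the closest results we know are the following. When $\eps=0$, planar fronts are stable \cite{Ka}, and the position of a bistable front follows (\ref{kpz}) with $\nu=0$ \cite{RR}. With noise, van den Bosch and Hupkes \cite{BH} proved stability of planar fronts over very long times on cylinders of fixed width. Sharp interface limits are known for noise that depends on time only \cite{Fu2}, \cite{We}. To our knowledge, (\ref{kpz}) has not been derived from (\ref{spde}) for any $f$. We derive it here for all fronts satisfying (\ref{pushed}).

Put
\begin{equation}\label{nu}
\lambda=\frac c2,\qquad\varphi(x)=\frac{e^{cx}U'(x)}{\int e^{cz}U'(z)^2dz},\qquad
\nu^2=\int\Big(\iint\varphi(z)\sigma(U(z))\varrho(z-x,y)\,dz\,dy\Big)^2dx .
\end{equation}
We have $\nu>0$, because the Fourier transform of $\int\varrho(\cdot,y)dy$ has only isolated zeros. By the solution of (\ref{kpz}) with initial data $\hh_0$ we mean the Hopf-Cole solution $\hh=\lambda^{-1}\log\mathsf Z$, where
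\begin{equation}\label{she}
\partial_t\mathsf Z=\partial_y^2\mathsf Z+\lambda\nu\mathsf Z\xi,\qquad\mathsf Z(0,\cdot)=e^{\lambda\hh_0}.
\end{equation}
For bounded continuous $\hh_0$ this equation has a unique solution with bounded moments. The solution is continuous and strictly positive, and its law is characterized by the associated martingale problem \cite{BC}, \cite{Mu}, \cite{BG}.

\begin{theorem}\label{main}
Assume (\ref{fcond})--(\ref{pushed}). There are a constant $c_2$ and deterministic speeds
\begin{equation}\label{speed}
c_\eps=c+c_2\eps^2+o(\eps^3)
\end{equation}
with the following property. Let $T>0$, let $\hh_0$ be smooth and bounded with all its derivatives, and let $u$ solve (\ref{spde}) with
\[
u(0,x,y)=U(x-\hh_0(\eps^2y)).
\]
Then there are continuous random functions $\hh_\eps$ on $[0,T]\times\R$ such that, as $\eps\to0$:

(i) with probability tending to one, for all $t\le T$, $|x|\le\eps^{-5}$ and $|y|\le\eps^{-2}$,
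\[
\big|u(\eps^{-4}t,x,\eps^{-2}y)-U\big(x-c_\eps\eps^{-4}t-\hh_\eps(t,y)\big)\big|\le\eps^{9/10};
\]

(ii) $\hh_\eps$ converges in law, locally uniformly, to the solution $\hh$ of (\ref{kpz}) with initial data $\hh_0$.
\end{theorem}

\begin{corollary}\label{goe}
Let $\hh_0=0$, and let $F_1$ be the GOE Tracy-Widom distribution function. For $s\in\R$ put
\[
x_\eps(t,s)=c_\eps\eps^{-4}t-\frac{c^3\nu^4t}{384}+s\Big(\frac{c\nu^4t}{32}\Big)^{1/3}.
\]
Then
\[
\lim_{t\to\infty}\limsup_{\eps\to0}\Big|\PP\big(u(\eps^{-4}t,x_\eps(t,s),0)\le\tfrac12\big)-F_1(s)\Big|=0 .
\]
\end{corollary}

\begin{proof}
Let $\partial_tY=\frac12\partial_y^2Y+Y\xi$ with $Y(0,\cdot)=1$. By the convergence of the KPZ equation to the KPZ fixed point \cite{QS}, \cite{Vi}, \cite{Wu}, the law of $(t/8)^{-1/3}(\log Y(t,0)+t/24)$ tends to $F_1$. By scaling, $\mathsf Z(t,0)$ has the law of $Y((\lambda\nu)^4t/2,0)$. Since $U(x-\hh)\le\frac12$ exactly when $\hh\le x$, the claim follows from Theorem \ref{main}.
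\end{proof}

{\it Remark on the scaling.} The only small parameter in (\ref{spde}) is $\eps$. The width of the front and the correlation length of the noise both stay of order one. So the noise changes the slope of the front and its shape by comparable amounts, of order $\eps$. Over a time $\eps^{-4}$, every interaction among these quantities up to fourth order is large enough to move the front. The main work is to show that their total effect is a change of speed.

{\it Remark on what is not covered.} The theorem is a weak noise result, and the limits in Corollary \ref{goe} are taken in the order shown. We prove nothing about KPZ fluctuations at fixed $\eps$. Pulled fronts are excluded, since we need a spectral gap. So is the Fisher-Wright coefficient $\sqrt{u(1-u)}$ of \cite{MMQ}, since we need $\sigma$ to be smooth.

{\it Remark on the method.} The splitting of $u$ into a phase and a shape is standard in stability theory \cite{Ka}. Exponentiating the height and controlling the resulting error is the strategy of \cite{BG} and \cite{DT}. We remove the error by adding correctors, in the manner of the perturbed test function method \cite{PSV}. The new step is the construction of these correctors for (\ref{spde}). It does not use an invariant measure or a theory of singular equations.

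The next section reduces Theorem \ref{main} to six lemmas. They are proved in Sections \ref{s:reg}--\ref{s:lin}.

\section{Outline of the proof}

\subsection{Reduction to a cylinder}

We fix $T$ and $\hh_0$, take $\eps$ small, and set
\begin{equation}\label{param}
T_\eps=T\eps^{-4},\qquad L=\eps^{-5},\qquad\delta=\eps^{0.99},\qquad K=\eps^{-0.001},\qquad\T=\R/L\mathbf Z .
\end{equation}
Constants $C$ do not depend on $\eps$. Functions on $\T$ are identified with $L$-periodic functions on $\R$.

We write $X\prec Y$ if $\PP(|X|>\eps^{-a}Y)=O(\eps^q)$ for all $a,q>0$. When $X$ depends on time and space, the event meant is that $|X|>\eps^{-a}Y$ somewhere in the range considered. This notation absorbs powers of $|\log\eps|$.

Stochastic convolutions are always estimated in the same way. We stop when the integrand first exceeds its $\prec$ bound by a factor $\eps^{-a}$. We then apply the Burkholder-Davis-Gundy (BDG) inequality at the points of a grid whose mesh is a high power of $\eps$. Kolmogorov's criterion fills in the grid, and crude H\"older bounds with constants $\eps^{-C}$ suffice for this. All our domains have size at most $\eps^{-C}$. So a bound $\prec Y^2$ on the quadratic variation gives a uniform bound $\prec Y$ on the convolution.

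Let $u^L$ solve (\ref{spde}) with the noise obtained by periodizing $\W|_{\{|y|\le L/2\}}$ in $y$. Its initial data is $U(x-h_0(y))$, where $h_0$ is periodic and
\[
h_0(y)=\chi(y/L)\,\hh_0(\eps^2y)\qquad\text{for }|y|\le L/2 .
\]
Here $\chi\in C_c^\infty(-\frac12,\frac12)$ equals $1$ on $[-\frac14,\frac14]$.

\begin{lemma}\label{l:cyl}
$u-u^L\prec\eps$ on $\{t\le T_\eps,\ |x|\le\eps^{-5},\ |y|\le\eps^{-4}\}$.
\end{lemma}

From now on, except in the proof of this lemma, $u$ means $u^L$ and $\W$ is a cylindrical Wiener process on $L^2(\R\times\T)$.

\subsection{Phase and shape}

Let $\la\cdot,\cdot\ra$ denote integration in $x$. Let $\omega(x)=1+e^{\lambda x}$, and let $H^k_\omega$ be the space with norm $|g|_k=\|\omega g\|_{H^k(\R)}$. For $k\ge1$ this is an algebra. By (\ref{front}) and (\ref{pushed}), the functions $U'$ and $\sigma(U)$ belong to every $H^k_\omega$, and $\varphi/\omega$ decays exponentially with all its derivatives. The linearization about the front is
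\[
A=\partial_x^2+c\partial_x+f'(U).
\]
We have $AU'=0$ and $A^*\varphi=0$. The normalization of $\varphi$ and an integration by parts give
\begin{equation}\label{pair}
\la U',\varphi\ra=1,\qquad\la U'',\varphi\ra=-\lambda .
\end{equation}
The next lemma is classical \cite{Sa}. We include a short proof in Section \ref{s:reg}.

\begin{lemma}\label{l:gap}
There is $\gamma>0$ such that $|e^{sA}g|_k\le C_ke^{-\gamma s}|g|_k$ for all $k$, all $s\ge0$, and all $g$ with $\la g,\varphi\ra=0$.
\end{lemma}

A {\it configuration} is a pair $\Psi=(p,v)$ of smooth functions of $y\in\R$, with $p(y)\in\R$, $v(y)\in\bigcap_kH^k_\omega$ and $\la v(y),\varphi\ra=0$. We use the norms
\[
\|\Psi\|_{k,\theta}=\sup_y\,(1+|y|)^{-\theta}\max_{j\le k}\big(|\partial_y^jp(y)|+|\partial_y^jv(y)|_k\big),\qquad\|\Psi\|_k=\|\Psi\|_{k,0},
\]
and the same notation for $p$ or $v$ alone. Let $P_s=e^{s\partial_y^2}$, and define the linear flow and its generator by
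\[
\Phi_s\Psi=(P_sp,\ e^{sA}P_sv),\qquad\Lambda\Psi=(p_{yy},\ Av+v_{yy}).
\]
The slope $p$ is a slow variable. By Lemma \ref{l:gap}, the shape $v$ is a fast one.

Define the phase $h(t,y)$, with $h(0,\cdot)=h_0$,  by continuity from
\begin{equation}\label{phase}
\la u(t,\cdot+h,y)-U,\varphi\ra=0 ,
\end{equation}
and put
\[
w=u(t,x+h,y),\qquad v=w-U,\qquad p=h_y,\qquad\Psi_t=(p,v),\qquad Z=e^{\lambda(h-c_\eps t)}.
\]
The speed $c_\eps$ will be chosen below; for now we only need $c_\eps\to c$. We check in Section \ref{s:reg} that $u$ is smooth in space. The derivative of (\ref{phase}) in $h$ is $J=\la w_x,\varphi\ra=1-\la v,\varphi'\ra$, which is close to $1$ when $v$ is small. By the implicit function theorem, $h$ is a well defined semimartingale, smooth and periodic in $y$, up to the time
\begin{equation}\label{tau}
\tau=T_\eps\wedge\inf\big\{t:\ \|\Psi_t\|_1\ge\delta\ \text{ or }\ \sup_y|\log Z(t,y)|\ge\log K\big\}.
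\end{equation}
Estimates involving $h$, $\Psi$ or $Z$ are always meant on $[0,\tau]\times\T$.

\begin{lemma}\label{l:reg}
$\|\Psi\|_k\prec\delta$ for every $k$.
\end{lemma}

Because of this lemma, we may lose any fixed number of derivatives in what follows.

To write the equation for $\Psi$, we shear the noise. Define $\tilde\W$ by
\[
\int\phi(t,x,y)\,d\tilde\W=\int\phi\big(t,x-h(t\wedge\tau,y),y\big)\,d\W .
\]
The shear is predictable and preserves Lebesgue measure, so $\tilde\W$ is again a cylindrical Wiener process. Let $\eta$ be an auxiliary spatial white noise on $\R\times\T$, regarded as periodic on $\R^2$. For a configuration $\Psi$, with $w=U+v$, set
\begin{align*}
n(x,y)&=\sigma(w(x,y))\iint\varrho\Big(x-x'+\int_{y'}^yp,\ y-y'\Big)\eta(dx',dy'),\\
m(y)&=-J^{-1}\la n,\varphi\ra,\\
b&=p^2w_{xx}-2pv_{xy}+f(w)-f(U)-f'(U)v,\\
\iota&=\E_\eta\big[\tfrac12m^2w_{xx}+m\,n_x\big].
\end{align*}
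The fields $n$ and $m$ are linear in $\eta$. For any such field we write $dn$, $dm$ for the martingale differential obtained by replacing $\eta$ with $d\tilde\W$.

In the new coordinates $\partial_y$ becomes $\partial_y-p\partial_x$. The It\^o-Wentzell formula and (\ref{front}) give
\[
dv=[Av+v_{yy}+b+\eps^2\iota]\,dt+w_x\,[dh-(c+p_y)dt]+\eps\,dn .
\]
Pairing with $\varphi$ determines $dh$. With $\Pi g=g-J^{-1}\la g,\varphi\ra w_x$, we get
\begin{align}
dh&=\big[c+h_{yy}-J^{-1}\la b+\eps^2\iota,\varphi\ra\big]dt+\eps\,dm,\label{heq}\\
dv&=\big[Av+v_{yy}+\Pi(b+\eps^2\iota)\big]dt+\eps\,\Pi\,dn.\label{veq}
\end{align}
Differentiating (\ref{heq}) in $y$ yields a closed equation of the form
\begin{equation}\label{Psieq}
d\Psi=[\Lambda\Psi+\mathcal N(\Psi)+\eps^2\mathcal I(\Psi)]\,dt+\eps\,dM,\qquad M=(m_y,\Pi n),
\end{equation}
in which $\mathcal N$ vanishes to second order at $\Psi=0$.

Let $m_0$ and $M_0$ be the values of $m$ and $M$ at $\Psi=0$. Then $dm_0$ is a Gaussian noise on $\R_+\times\T$, white in time. Its spatial covariance is the periodization of a fixed function $R\in C_c^\infty(\R)$, and (\ref{nu}) says that
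\begin{equation}\label{intR}
\int R(y)\,dy=\nu^2 .
\end{equation}

\subsection{The normal form}

By (\ref{heq}) and It\^o's formula,
\begin{equation}\label{Zeq}
dZ=\big[Z_{yy}+Z\big(\lambda\mathcal H+\eps^2\mathcal K-\lambda(c_\eps-c)\big)\big]dt+\eps\lambda Z\,dm,
\end{equation}
where
\[
\mathcal H=-J^{-1}\la b,\varphi\ra-\lambda p^2,\qquad
\mathcal K=-\lambda J^{-1}\la\iota,\varphi\ra+\tfrac12\lambda^2\E_\eta m^2 .
\]
The potential in (\ref{Zeq}) has size $\eps^2$, and we need it to be $o(\eps^4)$. The starting point is that $\mathcal H$ vanishes to second order at $\Psi=0$ and, by (\ref{pair}),
\begin{equation}\label{key}
\mathcal H(p,0)=0 .
\end{equation}
So each quadratic term of $\mathcal H$ contains a fast variable, and is a time derivative up to higher order. Removing these terms creates cubic ones, and some of those involve $p$ alone. Reflection symmetry in $y$ forces them to be either space derivatives or of high enough order in $\partial_y$ to be removed as well. The quartic terms need only a law of large numbers.

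The result of this procedure is the following. Put
\[
S_1=\eps^{-0.1},\qquad S_2=\eps^{-0.4}.
\]

\begin{lemma}\label{l:nf}
One can choose $c_\eps$, satisfying (\ref{speed}) and independent of $T$ and $\hh_0$, so that up to time $\tau$
\begin{equation}\label{nf}
d[Z(1+B)]=\big[Z_{yy}+(ZV)_y+ZF\big]dt+\eps Z\,(\lambda\,dm_0+dm_1+dm_2).
\end{equation}
Here $B,V,F$ are functions of $\Psi$, and $m_1,m_2$ are functions of $\Psi$ and $\eta$ which are linear in $\eta$. For $j=0,1,2$ and some $k$ they satisfy
\begin{gather}
\partial_y^jB\prec\delta^2,\qquad\partial_y^jV\prec\delta^3,\label{BV}\\
F\prec\|\Phi_{S_1}\Psi\|_k^4+\eps^2S_1\|\Phi_{S_2}\Psi\|_k^2+S_1S_2\delta^5,\label{Fbd}\\
\sup_{\|\phi\|_{L^2(\T)}\le1}\E_\eta\Big(\int_\T\phi\,m_1\,dy\Big)^2\prec\delta^2,\qquad\E_\eta m_2^2\prec\delta^4.\label{mbd}
\end{gather}
\end{lemma}

From (\ref{nf}) we will see that $h$ has the spatial regularity of $\eps$ times a Brownian motion. This improves the bound on $\Psi$ in (\ref{tau}), and it makes $F$ smaller than $\eps^4$.

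\begin{lemma}\label{l:boot}
We have $\|\Psi\|_1\prec K^2\eps$ and
\begin{equation}\label{approx}
Z_t-P_tZ_0-\eps\lambda\int_0^tP_{t-s}(Z_s\,dm_0)\prec\eps^{1/20}.
\end{equation}
\end{lemma}

\subsection{Comparison with the linear equation}

Let $Z^*$ solve
\begin{equation}\label{Zstar}
dZ^*=Z^*_{yy}\,dt+\eps\lambda Z^*dm_0,\qquad Z^*_0=Z_0 .
\end{equation}

\begin{lemma}\label{l:lin}
(i) On $[0,T_\eps]\times\T$ we have $Z^*>0$, $Z^*\prec1$ and $1/Z^*\prec1$.

(ii) $Z^*(\eps^{-4}t,\eps^{-2}y)$ converges in law, locally uniformly, to the solution $\mathsf Z$ of (\ref{she}).

(iii) The estimate (\ref{approx}) implies $Z-Z^*\prec\eps^{1/20}$ on $[0,\tau]\times\T$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
We have $K^2\eps=\eps^{0.998}$. By Lemmas \ref{l:boot} and \ref{l:lin}, with probability tending to one, $\|\Psi_\tau\|_1<\delta$ and $K^{-1}<Z_\tau<K$ everywhere. On this event $\tau=T_\eps$, by continuity. Set
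\[
\hh_\eps(t,y)=\lambda^{-1}\log Z\big((\eps^{-4}t)\wedge\tau,\ \eps^{-2}y\big).
\]
Up to time $\tau$ we have $|u^L-U(x-h)|\le C\|\Psi\|_1\le C\delta$. Together with Lemma \ref{l:cyl}, this gives (i). By Lemma \ref{l:lin}(i) and (iii), $\log Z-\log Z^*\prec\eps^{1/20}$. So (ii) follows from Lemma \ref{l:lin}(ii) and the positivity of $\mathsf Z$.
\end{proof}

\section{Localization and regularity}\label{s:reg}

\begin{proof}[Proof of Lemma \ref{l:cyl}]
The two solutions have the same initial data and the same smoothed noise on $\{|y|\le L/4\}$. Both noises have bounded covariance. So for either noise, any predictable $g$ and $q\ge2$, BDG and Minkowski's inequality give
\[
\Big\|\int_0^te^{(t-s)\Delta}(g_s\,dW)\Big\|_{L^q(\PP)}^2\le C\int_0^t\big(e^{(t-s)\Delta}\|g_s\|_{L^q(\PP)}\big)^2ds .
\]
For $\beta\ge2$ let
\[
N=\sup_{t,x,y}e^{-\beta t-|y|}\|(u-u^L)(t,x,y)\|_{L^q(\PP)}\le1 .
\]
Subtract the two mild equations. On $\{|y|\le L/4\}$ use that $f$ and $\sigma$ are Lipschitz. On the complement use that they are bounded, and that $1\le e^{|y|-L/4}$ there. Since $e^{s\Delta}e^{|y|}\le2e^{s+|y|}$, we obtain
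\[
N\le Ce^{-L/4}+C(\beta-1)^{-1/2}N .
\]
Hence $N\le Ce^{-L/4}$ for a large fixed $\beta$. On the set in the lemma, $\beta t+|y|=O(\eps^{-4})=o(L)$. So every moment of $u-u^L$ is exponentially small there, and the grid argument finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:gap}]
The operator $e^{\lambda x}Ae^{-\lambda x}=\partial_x^2+f'(U)-\lambda^2$ is self-adjoint on $L^2(\R)$. Its essential spectrum is bounded above by $\max(f'(0),f'(1))-\lambda^2<0$. It annihilates the positive $L^2$ function $-e^{\lambda x}U'$. So $0$ is the top of its spectrum, and is a simple isolated eigenvalue. If $\la g,\varphi\ra=0$ and $g_s=e^{sA}g$, it follows that $\|e^{\lambda x}g_s\|_{L^2}$ decays exponentially.

Near $-\infty$ we have $f'(U)\le f'(1)/2$. Therefore
\[
\frac d{ds}\|g_s\|_{L^2}^2\le2\int f'(U)g_s^2\le f'(1)\|g_s\|_{L^2}^2+C\|e^{\lambda x}g_s\|_{L^2}^2 ,
\]
which gives the case $k=0$. The general case follows from the parabolic estimates $|e^{sA}g|_k\le C|g|_k$ for $s\le1$ and $|e^Ag|_k\le C|g|_0$.
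\end{proof}

\begin{proof}[Proof of Lemma \ref{l:reg}]
Let $z(t,x,y)=u(t,x+c_\eps t,y)-U(x)$ and $[z]_N=\|\omega z\|_{H^N(\R\times\T)}$. With the noise shifted accordingly,
\[
dz=\big[\Delta z+c_\eps z_x+(c_\eps-c)U'+f(U+z)-f(U)\big]dt+\eps\sigma(U+z)\,dW .
\]
The map $\eta\mapsto g\,(\varrho*\eta)$ has Hilbert-Schmidt norm at most $C[g]_N$ with respect to $[\cdot]_N$. So for $N\ge2$ the coefficients are locally Lipschitz in this norm, and there is a local solution.

Since $|z|\le1$, Moser's composition estimate on each unit square gives
\[
[f(U+z)-f(U)]_N\le C[z]_N,\qquad[\sigma(U+z)]_N^2\le C([z]_N^2+L).
\]
Hence $X=[z]_N^2$ satisfies
\begin{equation}\label{energy}
dX\le\big(-[z]_{N+1}^2+CX+CL\big)dt+d\mathsf M,\qquad d\la\mathsf M\ra\le CX(X+L)\,dt,
\end{equation}
with $\mathsf M$ a local martingale. This rules out blowup, so $z$ is continuous in time in every norm $[\cdot]_N$.

A shift by $a$ in $x$ changes the weighted norms by a factor at most $Ce^{\lambda|a|}$. So for $t\le\tau$ we have $[z]_0^2\le CLK^3\le\eps^{-6}$. By interpolation, $[z]_{N+1}^2\ge C'X-C''[z]_0^2$ with $C'$ as large as we like. By (\ref{energy}) and It\^o's formula, the drift of $X^q$ before time $\tau$ is then at most
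\[
qX^{q-1}(-X+C\eps^{-6})\le C\eps^{-6q}.
\]
Also $X_0\le CL$. Optional stopping gives
\[
\PP\Big(\sup_{t\le\tau}X_t\ge\eps^{-6-a}\Big)\le C\eps^{aq}(1+T_\eps).
\]
Thus $[z]_N\prec\eps^{-3}$ for every $N$. The exponent does not depend on $N$.

Fix $t\le\tau$ and $y_0$, and consider $u(t,x+h(t,y_0),y)-U(x)$ on the strip $|y-y_0|\le1$. Its weighted $L^2$ norm is at most $C$, by (\ref{tau}). Its weighted $H^N$ norm is $\prec\eps^{-4}$ for every $N$. By interpolation its weighted $H^k$ norm is $\prec\eps^{-4k/N}$, and so $\prec1$, for every $k$. Differentiating (\ref{phase}) in $y$ and using $J\ge\frac12$, we get $\|\Psi\|_N\prec1$ for every $N$. A second interpolation, with $\|\Psi\|_1\le\delta$, gives $\|\Psi\|_k\prec\delta$.
\end{proof}

\section{Local forms}\label{s:forms}

This section sets up the algebra behind Lemma \ref{l:nf}. Besides the vanishing properties of $\mathcal N$ and $\mathcal H$, we use three facts about $\mathcal N,\mathcal I,\mathcal H,\mathcal K,m$ and $M$.

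{\it Locality.} Let $r$ be the radius of a disc about the origin containing the support of $\varrho$. The value of each field at $y$ depends only on $\Psi$ and $\eta$ over $[y-r,y+r]$.

{\it Symmetry.} The fields commute with translations in $y$. They also commute with the reflection
\[
\mathsf R\Psi(y)=(-p(-y),\,v(-y)),
\]
when $\eta$ and the scalar fields $\mathcal H,\mathcal K,m$ are reflected without change of sign. This follows from their formulas and from $\varrho(x,-y)=\varrho(x,y)$. Both symmetries preserve the law of $\eta$ and commute with $\Phi_s$.

{\it Smoothness.} The fields have Taylor expansions at $\Psi=0$ to every order. More precisely, given $j$ and $k$ there is $k'$ with the following property. The term of degree $j$ is a multilinear map. Its $\|\cdot\|_k$ norm over a unit interval is at most $C$ times the product of the $\|\cdot\|_{k'}$ norms of its arguments over the $r$-neighborhood of that interval. The remainder after this term is at most $C\|\Psi\|_{k'}^{j+1}$ when $\|\Psi\|_{k'}$ is small. For $m$ and $M$ these bounds hold in every $L^q(\PP_\eta)$.

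To see this, note that the fields are built from derivatives, products, pairing with $\varphi$, division by $J$, and maps $v\mapsto g(U+v)-g(U)$ with $g$ smooth. The last are smooth on the algebra $H^k_\omega$. The Gaussian integral in $n$, and each of its derivatives in $x$, $y$ and $p$, has variance bounded uniformly in $x$ and $y$. It is multiplied by $\sigma(w)\in H^k_\omega$. This gives the bounds in $L^2(\PP_\eta)$ at each $y$. Sobolev's inequality in $y$ and the equivalence of Gaussian moments give the rest.

For the Gaussian fields, a supremum over $\T$ costs a factor $L^{1/q}$ with $q$ arbitrary, which is $\prec1$. A supremum over $\R$ with an extra weight $(1+|y|)^{-1}$ costs only a constant.

A {\it form} of degree $j$ is a real symmetric $j$-linear function $Q$ of configurations. It may depend on $\eps$. We write $Q(\Psi)=Q(\Psi,\dots,\Psi)$, and denote the first two derivatives of this polynomial by $Q'[\cdot]$ and $Q''[\cdot,\cdot]$. A form defines the field $y\mapsto Q(\Psi(y+\cdot))$, which we also call $Q$. Thus $\partial_yQ=Q'[\Psi_y]$. We say that:
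\begin{itemize}
\item $Q$ has {\it size} $S$ if, for some fixed $k$, $Q(\Psi_1,\dots,\Psi_j)\prec S\prod_i\|\Psi_i\|_k$ uniformly over periodic configurations. It is {\it bounded} if it has size $1$.
\item $Q$ is {\it localized} if for every $\theta\ge0$ there are $k$ and $C$ such that $|Q(\Psi_1,\dots,\Psi_j)|\le C\prod_i\|\Psi_i\|_{k,\theta}$. Such a form is defined on all configurations of polynomial growth, and is bounded.
\item $Q$ is {\it even} if $Q\circ\mathsf R=Q$.
\item $Q$ is {\it slow} if $Q(p,v)=Q(p,0)$, and {\it fast} if $Q(p,0)=0$.
\end{itemize}
Every form splits as $Q=Q^{\rm s}+Q^{\rm f}$, with $Q^{\rm s}(p,v)=Q(p,0)$ slow and $Q^{\rm f}$ fast. Both parts are localized and even if $Q$ is. The {\it weight} of a term $\eps^{2i}Q$, with $Q$ of degree $j$, is $2i+j$. By Lemma \ref{l:reg}, along the solution such a term is $\prec S\delta^{2i+j}$ when $Q$ has size $S$, and so are its $y$ derivatives.

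We look for the speed in the form
\[
c_\eps=c+a_2\eps^2+a_4\eps^4,\qquad|a_2|\le C,\qquad a_4\prec S_1S_2,
\]
where $a_2$ and $a_4$ may depend on $\eps$. Put $\mathcal R=\lambda\mathcal H+\eps^2(\mathcal K-\lambda a_2)$. By (\ref{Psieq}), (\ref{Zeq}) and It\^o's formula, any form $B$ of finite size satisfies
\begin{equation}\label{ito}
d(ZB)=Z\big[\G B-\lambda a_4\eps^4B\big]dt+\eps Z\big(\lambda B\,dm+B'[dM]\big),
\end{equation}
where
\begin{align}
\G B={}&B'[\Lambda\Psi+\mathcal N+\eps^2\mathcal I]+(\lambda p_y+\lambda^2p^2+\mathcal R)B\nonumber\\
&+\eps^2\E_\eta\big(\tfrac12B''[M,M]+\lambda m\,B'[M]\big).\label{gen}
\end{align}
Define
\[
\LL B=B'[\Lambda\Psi],\qquad\Gamma B=\tfrac12\E_\eta B''[M_0,M_0].
\]

\begin{lemma}\label{l:exp}
Let $B$ have degree $j$ and size $S$. Along the solution,
\[
\G B-\big(\LL B+\eps^2\Gamma B+\G_1B+\G_2B\big)\prec S\delta^{j+3},
\]
where $\G_iB$ is a sum of terms of weight $j+i$. The form $\Gamma B$ and the forms occurring in $\G_iB$ have size $S$. They are localized and even if $B$ is. The operator $\G_1$ does not depend on $a_2$.
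\end{lemma}

\begin{proof}
Insert the Taylor expansions into (\ref{gen}) and sort by weight. Since $\mathcal N$ starts at degree two, only $\LL B$ and $\eps^2\Gamma B$ have weight $j$, and all other terms have larger weight. The constant $a_2$ first appears at weight $j+2$. The sizes and the bound on the remainder follow from smoothness and Lemma \ref{l:reg}. Evenness follows from symmetry.

By locality, a Taylor term of degree $i$ maps arguments bounded in $\|\cdot\|_{k',\theta}$ to a field bounded in $\|\cdot\|_{k,i\theta+1}$. For $m$ and $M$ this holds in $L^2(\PP_\eta)$. A localized $B$ is continuous for every polynomial weight, so the resulting forms are localized.
\end{proof}

Since $\LL$ is differentiation along the flow $\Phi_s$,
\begin{equation}\label{homol}
\LL\int_0^SQ\circ\Phi_s\,ds=Q\circ\Phi_S-Q .
\end{equation}
We write $\Ss Q=\int_0^\infty Q\circ\Phi_s\,ds$ when the integral converges. The next lemma provides all the correctors we need below weight four.

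\begin{lemma}\label{l:corr}
Let $Q$ be localized and even.

(i) If $Q$ is fast, then $\Ss Q$ is localized and even, and $\LL\Ss Q=-Q$.

(ii) If $Q$ is slow of degree one, then $Q=\partial_yV$ for a bounded form $V$ of degree one.

(iii) If $Q$ is slow of degree three, there are bounded forms $B,V_3,V_1$ of degrees $3,3,1$ such that
\[
Q+\LL B=\partial_yV_3,\qquad\Gamma B=\partial_yV_1 .
\]
\end{lemma}

\begin{proof}
(i) Split each argument into its $p$ and $v$ parts. Every nonzero term has at least one $v$ argument. The semigroup $P_s$ has norm at most $C(1+s)^{\theta/2}$ for $\|\cdot\|_{k,\theta}$. So Lemma \ref{l:gap} gives
\[
|Q(\Phi_s\Psi_1,\dots,\Phi_s\Psi_j)|\le Ce^{-\gamma s}(1+s)^{j\theta/2}\prod_i\|\Psi_i\|_{k,\theta}.
\]
Integrate in $s$ and use (\ref{homol}).

(ii) The reflection sends the constant slope $1$ to $-1$, so $Q(1)=0$. Define
\[
V_Q(p)=Q\Big(y\mapsto\int_0^yp\Big).
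\]
Then $\partial_yV_Q=V_Q(p_y)=Q(p-p(0))=Q(p)$. Moreover,
\begin{equation}\label{prim}
|Q(p)|\le\kappa\|p\|_{k,1}\ \text{ for all }p\qquad\Longrightarrow\qquad|V_Q(p)|\le\kappa\|p\|_k .
\end{equation}

(iii) Expand each argument as
\[
p(y)=p(0)+p'(0)y+\tfrac12p''(0)y^2+\tilde p(y),\qquad\|\tilde p\|_{k,3}\le C\|p'''\|_k .
\]
The reflection sends $y^i$ to $(-1)^{i+1}y^i$. Hence $Q(y^{i_1},y^{i_2},y^{i_3})=0$ when $i_1+i_2+i_3$ is even. So the only term of $Q(p)$ with fewer than three derivatives is $3Q(1,1,y)\,p^2p_y$. This equals $\partial_yV_3$ for $V_3=Q(1,1,y)\,p^3$.

Let $\bar Q=Q-\partial_yV_3$, which is localized, even and slow. Each of its terms carries at least three derivatives, and $\|\partial_y^iP_sp\|_k\le C(1+s)^{-i/2}\|p\|_{k+i}$. Therefore
\[
|\bar Q(P_sp_1,P_sp_2,P_sp_3)|\le C(1+s)^{-3/2}\prod_i\|p_i\|_{k+3}.
\]
So $B=\Ss\bar Q$ is bounded, and $\LL B=-\bar Q$ by (\ref{homol}).

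It remains to compute $\Gamma B$. The slope component of $M_0$ is $\zeta=\partial_ym_0$. Thus
\[
\Gamma B(p)=3\int_0^\infty\ell_s(P_sp)\,ds,\qquad\ell_s(p)=\E_\eta\bar Q(p,P_s\zeta,P_s\zeta).
\]
The Fourier transform $\hat R$ decays rapidly. So for every $i\ge0$, uniformly in $L$,
\[
\E_\eta|\partial_y^iP_s\zeta(y)|^2=\frac1L\sum_{\kappa\in2\pi\mathbf Z/L}\kappa^{2i+2}e^{-2s\kappa^2}\hat R(\kappa)\le C(1+s)^{-3/2}.
\]
Apply Sobolev's inequality on unit intervals and sum against $(1+|y|)^{-2}$. This gives $\E_\eta\|P_s\zeta\|_{k,1}^2\le C(1+s)^{-3/2}$, and hence
\[
|\ell_s(p)|\le C(1+s)^{-3/2}\|p\|_{k,1}.
\]
Each $\ell_s$ is even, so the proof of (ii) applies to it. By (\ref{prim}), the form $V_1(p)=3\int_0^\infty V_{\ell_s}(P_sp)\,ds$ is bounded, and $\Gamma B=\partial_yV_1$.
\end{proof}

\section{Proof of Lemma \ref{l:nf}}\label{s:nf}

Let $B$ be any finite sum of forms. By (\ref{Zeq}) and (\ref{ito}),
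\begin{align}
d[Z(1+B)]={}&\big[Z_{yy}+Z\big(\mathcal R+\G B-\lambda a_4\eps^4(1+B)\big)\big]dt\nonumber\\
&+\eps Z\big(\lambda(1+B)\,dm+B'[dM]\big).\label{master}
\end{align}
Write $\mathcal R_i$ for the part of $\mathcal R$ of weight $i$. The forms occurring in $\mathcal R_i$ are localized and even, and $\mathcal R-\mathcal R_2-\mathcal R_3-\mathcal R_4\prec\delta^5$. We construct $B$ one weight at a time. A subscript on $B$, $Q$, $V$ or $\mathcal H$ indicates the degree.

{\it Weight two.} We have $\mathcal R_2=\lambda\mathcal H_2+\eps^2(\mathcal K(0)-\lambda a_2)$, and $\mathcal H_2$ is fast by (\ref{key}). Choose
\[
B_2=\lambda\Ss\mathcal H_2,\qquad\lambda a_2=\mathcal K(0)+\Gamma B_2 .
\]
By Lemma \ref{l:corr}(i), $B_2$ is localized and even, and
\[
\mathcal R_2+\LL B_2+\eps^2\Gamma B_2=0 .
\]
Neither $B_2$ nor $\mathcal K(0)$ depends on $\eps$. The number $\Gamma B_2$ depends on $\eps$ only through the period of $\eta$. Couple $\eta$ with a white noise on $\R^2$ so that they agree on $\{|y|\le L/2\}$. Since $B_2$ is localized, we find $a_2=c_2+O(L^{-1})$ for a constant $c_2$.

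{\it Weight three.} By Lemma \ref{l:exp},
\[
\mathcal R_3+\G_1B_2=Q_3+\eps^2Q_1
\]
with $Q_3$ and $Q_1$ localized and even. Apply Lemma \ref{l:corr}(iii) to $Q_3^{\rm s}$, and call the resulting forms $B_3^{\rm s},V_3,V_1$. The form $\bar Q_1=Q_1+\Gamma\Ss Q_3^{\rm f}$ is localized and even. By Lemma \ref{l:corr}(ii), its slow part is $\partial_y\bar V_1$ with $\bar V_1$ bounded. Put
\[
B_3=\Ss Q_3^{\rm f}+B_3^{\rm s},\qquad B_1=\Ss\bar Q_1^{\rm f},\qquad V=V_3+\eps^2(V_1+\bar V_1).
\]
All these forms are bounded. Since $\Gamma B_1=0$,
\[
Q_3+\eps^2Q_1+(\LL+\eps^2\Gamma)(B_3+\eps^2B_1)=\partial_yV .
\]
Now $Z\partial_yV=(ZV)_y-\lambda ZpV$, and $pV$ has weight four.

{\it Weight four.} The terms of this weight produced so far are
\[
\mathcal R_4+\G_2B_2+\G_1(B_3+\eps^2B_1)-\lambda pV=Q_4+\eps^2Q_2+\eps^4Q_0,
\]
with $Q_4,Q_2,Q_0$ bounded. Here we run the linear flow for a finite time only. Define in turn
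\begin{gather*}
\hat B_4=\int_0^{S_1}Q_4\circ\Phi_s\,ds,\qquad\hat Q_2=Q_2+\Gamma\hat B_4,\\
\hat B_2=\int_0^{S_2}\hat Q_2\circ\Phi_s\,ds,\qquad\lambda a_4=Q_0+\Gamma\hat B_2 .
\end{gather*}
The flow $\Phi_s$ is bounded in each norm $\|\cdot\|_k$, uniformly in $s$. So $\hat B_4$ and $\hat Q_2$ have size $S_1$, the form $\hat B_2$ has size $S_1S_2$, and $a_4\prec S_1S_2=\eps^{-1/2}$. This proves (\ref{speed}). By (\ref{homol}),
\begin{align*}
Q_4+\eps^2Q_2+\eps^4(Q_0-\lambda a_4)+(\LL+\eps^2\Gamma)(\hat B_4+\eps^2\hat B_2)\\
=Q_4\circ\Phi_{S_1}+\eps^2\hat Q_2\circ\Phi_{S_2}.
\end{align*}

{\it The drift.} Take
\[
B=B_2+B_3+\eps^2B_1+\hat B_4+\eps^2\hat B_2
\]
in (\ref{master}). By Lemma \ref{l:exp}, all drift terms not yet accounted for are $Z$ times a quantity $\prec S_1S_2\delta^5$. This gives the drift in (\ref{nf}) and the bound (\ref{Fbd}). Since $S_1S_2\delta\le1$, we also have (\ref{BV}).

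{\it The noise.} The martingale part of (\ref{master}) has the form stated in (\ref{nf}), with
\[
m_1=\lambda(m-m_0)+B_2'[M],\qquad m_2=\lambda Bm+(B-B_2)'[M].
\]
Counting weights gives $(\E_\eta m_2^2)^{1/2}\prec\delta^2+S_1S_2\delta^3\le2\delta^2$.

For $m_1$, cut $\T$ into intervals $\T_i$ of length between $1$ and $2$. Let $m_1^i$ be the field obtained from $m_1$ by restricting $\eta$ to $\R\times\T_i$. With this restriction, $m$, $m_0$ and $M$ vanish at distance more than $r$ from $\T_i$. Since $B_2$ is localized,
\[
\big(\E_\eta m_1^i(y)^2\big)^{1/2}\prec\delta\,(1+{\rm dist}(y,\T_i))^{-2}.
\]
The $m_1^i$ are independent and centered under $\PP_\eta$. By Minkowski's inequality and then Cauchy-Schwarz,
\[
\E_\eta\Big(\int_\T\phi\,m_1\Big)^2\prec\delta^2\sum_i\Big(\int_\T\frac{|\phi(y)|\,dy}{(1+{\rm dist}(y,\T_i))^2}\Big)^2\le C\delta^2\|\phi\|_{L^2(\T)}^2,
\]
uniformly in $\phi$. This proves (\ref{mbd}).\qed

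\section{Proof of Lemma \ref{l:boot}}\label{s:boot}

We begin with the shape. In (\ref{veq}) we have $v(0)=0$, and the range of $\Pi$ is orthogonal to $\varphi$. By Lemma \ref{l:reg}, $\Pi(b+\eps^2\iota)\prec\delta^2$ in every norm, and $\E_\eta\|\Pi n\|_k^2\prec1$. Duhamel's formula, Lemma \ref{l:gap} and BDG in the Hilbert space $H^k_\omega$ give
\begin{equation}\label{vbd}
\|v\|_k\prec\delta^2+\eps\le2\eps\qquad\text{for every }k.
\end{equation}

For the slope, write $Z_{yy}=[Z(1+B)]_{yy}-(ZB)_{yy}$ in (\ref{nf}) and pass to the mild form:
\begin{equation}\label{mild}
Z_t=P_tZ_0+\eps\lambda\int_0^tP_{t-s}(Z_s\,dm_0)+I_0+I_1+I_2+I_3+I_4,
\end{equation}
where
\begin{gather*}
I_0=P_t[(ZB)(0)]-(ZB)(t)-\int_0^tP_{t-s}(ZB)_{yy}\,ds,\\
I_1=\int_0^tP_{t-s}(ZV)_y\,ds,\qquad I_2=\int_0^tP_{t-s}(ZF)\,ds,\\
I_3=\eps\int_0^tP_{t-s}(Z\,dm_1),\qquad I_4=\eps\int_0^tP_{t-s}(Z\,dm_2).
\end{gather*}
Let $G_s$ be the heat kernel on $\T$. For $s\le T_\eps\le L^2$ it satisfies
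\begin{gather}
\|\partial_y^jG_s\|_{L^1}\le Cs^{-j/2},\qquad\|G_s(\cdot+d)-G_s\|_{L^1}\le C\min(1,ds^{-1/2}),\label{hk1}\\
\|G_s\|_{L^2}^2\le Cs^{-1/2},\qquad\int_0^\infty\|G_s(\cdot+d)-G_s\|_{L^2}^2\,ds\le Cd .\label{hk2}
\end{gather}
By (\ref{tau}) and Lemma \ref{l:reg}, $Z$ and its derivatives are $\prec K$. So (\ref{BV}) and (\ref{hk1}) give
\[
\partial_y^2P_s(ZB)\prec K\delta^2(1+s)^{-1},\qquad\partial_y^2P_s(ZV)\prec K\delta^3(1+s)^{-1}.
\]
We use these and (\ref{hk1}) for $I_0,I_1,I_2$. For $I_3$ we use the first bound in (\ref{mbd}) with (\ref{hk2}). For $I_4$ we use the second bound in (\ref{mbd}) with Minkowski's inequality and (\ref{hk1}). If $F\prec\bar F$ with $\bar F$ deterministic, we obtain the following bounds, in the sense of $\prec$.
\[
\begin{array}{c|c|c}
&\text{supremum}&\text{increment in $y$ over a distance at most $d$, for }d\ge1\\\hline
I_0&K\delta^2&K\delta^2\\
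I_1&K\delta^3\eps^{-2}&K\delta^3d\\
I_2&K\bar F\eps^{-4}&K\bar F\eps^{-2}d\\
I_3&K\delta&K\eps\delta\,d^{1/2}\\
I_4&K\delta^2\eps^{-1}&K\eps\delta^2d
\end{array}
\]
The increments of $P_tZ_0$ are at most $C\eps^2d$. Those of the $dm_0$ integral are $\prec K\eps d^{1/2}$, by (\ref{hk2}) and the integrability of $R$.

We use the table twice. First, $\|\Phi_S\Psi\|_k\prec\delta$ for every $S$, so (\ref{Fbd}) allows $\bar F=\eps^{3.8}$. Since $Z\ge K^{-1}$, the right column gives
\begin{equation}\label{holder}
h(t,y)-h(t,y')\prec K^2\big(\eps\,d^{1/2}+\eps^{3/2}d\big),\qquad d=1+|y-y'|.
\end{equation}
In particular the oscillation of $h$ on unit intervals is $\prec K^2\eps$. Interpolating with Lemma \ref{l:reg}, we get $\|p\|_k\prec K^2\eps$. With (\ref{vbd}), this proves the first claim.

Next, integrate (\ref{holder}) against derivatives of the heat kernel, using
\[
\partial_y^jP_Sp(y)=\int\partial_y^{j+1}G_S(y-y')\,[h(y')-h(y)]\,dy'.
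\]
This gives $\|P_Sp\|_k\prec K^2\eps S^{-1/4}$ for $1\le S\le\eps^{-2}$. The shape component of $\Phi_S\Psi$ decays exponentially in $S$. Therefore
\[
\|\Phi_S\Psi\|_k\prec\delta S^{-1/4}\qquad\text{for }S=S_1,S_2 .
\]
Now (\ref{Fbd}) improves to
\[
F\prec\delta^4S_1^{-1}+\eps^2\delta^2S_1S_2^{-1/2}+S_1S_2\delta^5=\eps^{4.06}+\eps^{4.08}+\eps^{4.45}.
\]
With $\bar F=\eps^{4.06}$, every entry in the supremum column is at most $\eps^{1/20}$. By (\ref{mild}), this is (\ref{approx}).\qed

\section{The linear equation}\label{s:lin}

Here we prove Lemma \ref{l:lin}. Since $R$ is integrable, BDG and (\ref{hk2}) give, for predictable $g$, $q\ge2$ and $t\le T_\eps$,
\begin{equation}\label{bdg}
\Big\|\eps\int_0^tP_{t-s}(g_s\,dm_0)(y)\Big\|_{L^q(\PP)}^2\le C\eps^2\int_0^t(t-s)^{-1/2}\sup_{y'}\|g_s(y')\|_{L^q(\PP)}^2\,ds .
\end{equation}
In the time variable $\eps^4t$ the factor $\eps^2$ disappears. So Gronwall's lemma for this kernel applies with constants independent of $\eps$.

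{\it Proof of (i).} By (\ref{bdg}), all moments of $Z^*(t,y)$ are bounded uniformly in $\eps$, $t$ and $y$. Hence $Z^*\prec1$.

For the lower bound we follow the concentration argument of Moreno Flores \cite{MF}. By the Feynman-Kac formula \cite{BC}, $Z^*$ is positive and is increasing in $Z_0$. Since $Z_0$ is bounded below, we may take $Z_0=1$. Then, for fixed $(t,y)$,
\[
Z^*=\E_\beta\exp\big\{\tilde\W(k_\beta)-\tfrac12|k_\beta|^2\big\}.
\]
Here $\beta$ is a Brownian motion on $\T$ with generator $\partial_y^2$ started at $y$, and the vectors $k_\beta$ in the Cameron-Martin space satisfy
\[
(k_\beta,k_{\beta'})=\Theta:=\eps^2\lambda^2\int_0^tR(\beta_s-\beta'_s)\,ds .
\]
For independent $\beta,\beta'$ with any starting points, $\eps^2\int_0^s|R|(\beta-\beta')$ has mean at most $C\eps^2\sqrt s$. Cut $[0,T_\eps]$ into a bounded number of pieces and apply Khasminskii's lemma on each. This shows that all exponential moments of $|\Theta|$ are bounded.

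Let $\nabla$ be the gradient in Cameron-Martin directions. We have
\[
\E Z^*=1,\qquad\E(Z^*)^2=\E_{\beta,\beta'}e^\Theta\le C,\qquad\E|\nabla Z^*|^2=\E_{\beta,\beta'}\Theta e^\Theta\le C .
\]
By the Paley-Zygmund and Markov inequalities, there is $C_1$ such that the event
\[
\Omega_0=\{Z^*\ge\tfrac12,\ |\nabla\log Z^*|\le C_1\}
\]
has probability at least $1/C_1$. By Jensen's inequality, shifting a noise in $\Omega_0$ by a Cameron-Martin vector $g$ leaves $\log Z^*\ge-\log2-C_1|g|$. The Gaussian isoperimetric inequality now gives
\[
\PP(\log Z^*<-\log2-C_1a)\le Ce^{-a^2/4},\qquad a\ge0 .
\]
So all negative moments are bounded as well. The grid argument gives $1/Z^*\prec1$.

{\it Proof of (ii).} Let $\mathsf Z_\eps(t,y)=Z^*(\eps^{-4}t,\eps^{-2}y)$. It solves the stochastic heat equation with noise covariance $\lambda^2\eps^{-2}R(\eps^{-2}y)$, periodized with period $\eps^{-3}$. Its initial data equals $e^{\lambda\hh_0}$ on $|y|\le\eps^{-3}/4$. The moment bounds and the usual heat kernel estimates give
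\[
\|\mathsf Z_\eps(t,y)-\mathsf Z_\eps(t',y')\|_{L^q(\PP)}\le C\big(|t-t'|^{1/4}+|y-y'|^{1/2}\big),
\]
so the family is tight. For $\phi\in C_c^\infty(\R)$ and small $\eps$, the martingale part of $\int\mathsf Z_\eps\phi\,dy$ has quadratic variation
\[
\lambda^2\int_0^t\iint(\phi\mathsf Z_\eps)(s,y)\,(\phi\mathsf Z_\eps)(s,y')\,\eps^{-2}R(\eps^{-2}(y-y'))\,dy\,dy'\,ds .
\]
By (\ref{intR}) and the H\"older bound, this differs from $\lambda^2\nu^2\int_0^t\int\phi^2\mathsf Z_\eps^2\,dy\,ds$ by a term tending to $0$ in every $L^q(\PP)$. So each limit point has bounded moments and solves the martingale problem for (\ref{she}). It therefore has the law of $\mathsf Z$.

{\it Proof of (iii).} Define, for all $t\le T_\eps$,
\begin{align*}
Y_t&=\eps\lambda\int_0^tP_{t-s}\big(1_{s\le\tau}(Z_s-Z^*_s)\,dm_0\big),\\
e_t&=1_{t\le\tau}\Big(Z_t-P_tZ_0-\eps\lambda\int_0^tP_{t-s}(1_{s\le\tau}Z_s\,dm_0)\Big).
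\end{align*}
Then $Z-Z^*=Y+e$ up to time $\tau$. By (\ref{approx}), $e\prec\eps^{1/20}$. By (\ref{bdg}) and $Z\le K$, every $L^q(\PP)$ norm of $e_t(y)$ is at most $CK$. These two facts give $\|e_t(y)\|_{L^q(\PP)}\le C\eps^{1/20-a}$ for all $q$ and all $a>0$. By (\ref{bdg}) and Gronwall's lemma, $Y_t(y)$ satisfies the same bounds. The grid argument gives $Y\prec\eps^{1/20}$, and hence $Z-Z^*\prec\eps^{1/20}$.\qed

\end{document}
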